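# Length–weight duality in the categorical Donaldson–Thomas theory of $\mathbb C^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The categorical Hall algebra of $\mathbb C^3$, or equivalently the sum of the derived categories of the stacks of commuting matrices, categorifies half of the elliptic Hall algebra. We lift the $GL_2(\mathbb Z)$-symmetries of this algebra to equivalences of dg-categories.

We first show that the category of positive slopes in length $d$ and weight $v$ is equivalent to the one in length $v$ and weight $d$. The equivalence reverses Hall products, and it turns the tensor product with the tautological bundle into a Hecke operator. We then obtain an equivalence for every element of $GL_2(\mathbb Z)$, on the largest range of slopes where both sides are defined.

## 1. Introduction

### 1.1. Quasi-BPS categories

Let $V$ be a complex vector space of dimension $d$, and put
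$$\mathfrak g=\operatorname{End}(V),\qquad \mathcal X(d)=\mathfrak g^{\oplus 3}/GL(V),\qquad W=\operatorname{Tr}X[Y,Z].$$
The torus $T=\{t_1t_2t_3=1\}$ scales the three matrices. For $\mathbf a=(d,v)$, consider the category
$$\mathcal D(\mathbf a)=\mathrm{MF}^{\mathrm{gr}}_T(\mathcal X(d),W)_v\simeq D^b_T(\mathscr C(d))_v .\tag{1.1}$$
Here $v$ is the weight of the scalar matrices, $\mathscr C(d)$ is the derived stack of commuting pairs, and the equivalence is Koszul duality [Is, Hi]. We call $d$ the *length* and $\mu(\mathbf a)=v/d$ the *slope*. The Hall product $*$ makes the sum of these categories monoidal.

Pădurariu and Toda [PT1, PT2] study the quasi-BPS categories $\mathbb S(\mathbf a)=\mathbb S(d)_v\subset\mathcal D(\mathbf a)$. These are defined by bounds on weights, which we recall in Subsection 2.2.

### 1.2. Semiorthogonal decompositions

By [P1, P2], there is a semiorthogonal decomposition
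$$\mathcal D(\mathbf a)=\big\langle\, \mathbb S(\mathbf a_1)*\cdots*\mathbb S(\mathbf a_k)\ \big|\ \textstyle\sum\mathbf a_i=\mathbf a,\ \ \mu(\mathbf a_1)<\cdots<\mu(\mathbf a_k)\,\big\rangle .\tag{1.2}$$
For an interval $I\subset\mathbb Q$, let $\mathcal D_I(\mathbf a)$ be the subcategory generated by the summands with all slopes in $I$. The sum $\mathcal D_I$ of these subcategories is closed under $*$. The summands for $I=[0,1)$ are the ones that occur in the DT category of the Hilbert scheme of points on $\mathbb C^3$ [PT1].

### 1.3. The symmetry of the elliptic Hall algebra

The localized Grothendieck ring of $\bigoplus\mathcal D(\mathbf a)$ is the positive half of the elliptic Hall algebra [SV, Ne, PT1]. The generators of that algebra are indexed by lattice vectors. At trivial central charge, $SL_2(\mathbb Z)$ acts on the algebra by permuting them [BS].

On the stacks $\mathcal X(d)$, only the symmetries $(d,v)\mapsto(d,\pm v+md)$ are visible, since the others change the size of the matrices. We show that all of them come from equivalences of categories.

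Let $E_k\in\mathcal D(1,k)$ be the structure sheaf with weight $k$, and put $E=E_0$. For $A\in\mathcal D_{>0}$ there is a functorial triangle
$$A*E\to E*A\to \mathsf H A,\qquad \mathsf HA\in\mathcal D_{>0}.$$
We call $\mathsf H$ the *Hecke operator*. It raises the length by one, whereas the *Wilson operator* $-\otimes V$ raises the weight by one.

**Theorem 1.1** (Subsection 5.4). *For all $d,v>0$ there is an equivalence of dg-categories*
$$\Psi\colon\mathcal D_{>0}(d,v)\xrightarrow{\ \sim\ }\mathcal D_{>0}(v,d)$$
*which takes $\mathbb S(d)_v$ onto $\mathbb S(v)_d$. There are natural isomorphisms*
$$\Psi^2\cong\mathrm{id},\qquad \Psi(A*B)\cong\Psi B*\Psi A,\qquad \Psi(A\otimes V)\cong\mathsf H(\Psi A).$$

In Section 4 we attach an object $\mathcal E_{\mathbf a}\in\mathbb S(\mathbf a)$ to each primitive vector $\mathbf a$. Up to normalization, its class is the generator of the elliptic Hall algebra indexed by $\mathbf a$.

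**Theorem 1.2** (Subsection 5.4). *Let $g\in GL_2(\mathbb Z)$. Let $I$ be an interval such that $g\mathbf a$ has positive length whenever $\mathbf a$ has positive length and slope in $I$. Write $gI$ for the resulting interval of slopes. Then there are equivalences of dg-categories*
$$F_g\colon\mathcal D_I(\mathbf a)\xrightarrow{\ \sim\ }\mathcal D_{gI}(g\mathbf a).$$
*They take $\mathbb S(\mathbf a)$ onto $\mathbb S(g\mathbf a)$ and $\mathcal E_{\mathbf a}$ to $\mathcal E_{g\mathbf a}$. Up to natural isomorphism, they preserve Hall products if $\det g=1$ and reverse them if $\det g=-1$.*

These equivalences identify the gluing between the summands of (1.2), as well as the summands themselves. For example, take the direct sum of the products of $\mathcal E_{\mathbf a_1},\dots,\mathcal E_{\mathbf a_k}$ in all possible orders. Up to quasi-isomorphism, its endomorphism dg-algebra depends only on the $GL_2(\mathbb Z)$-orbit of $(\mathbf a_1,\dots,\mathbf a_k)$.

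We do not treat coherence. In particular, we do not prove that the isomorphisms for Hall products are associative, or that $F_gF_{g'}\cong F_{gg'}$.

### 1.4. The shear functor

Both theorems come from one construction. The top exterior power of the Wilson operator is $-\otimes\det V$, which realizes $(d,v)\mapsto(d,v+d)$. We define exterior powers $\mathsf H^{(n)}$ of the Hecke operator, and show that in weight $v$ the operator $\mathsf H$ behaves like a vector bundle of rank $v$.

**Theorem 1.3** (Theorem 5.1). *On $\mathcal D_{>0}(d,v)$, the functor $\mathsf H^{(n)}$ vanishes for $n>v$, and $\mathsf H^{(v)}$ is an equivalence onto $\mathcal D_{(0,1)}(d+v,v)$.*

### 1.5. The case of a single slope

When $I$ is a point, we obtain the two statements expected in [PT2, Subsection 1.5].

**Corollary 1.4** (Subsection 5.4). *If $\gcd(d,v)=1$, then $\mathbb S(nd)_{nv}\simeq\mathbb S(n)_0$ for all $n$. The category $\mathbb S(d)_v\simeq\mathrm{MF}^{\mathrm{gr}}_T(\mathbb C^3,0)$ is generated by the complex of [PT2, Definition 2.3].*

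### 1.6. Related work

Cautis, Pădurariu and Toda have announced a computation of the quasi-BPS categories, with applications to relations between Hecke correspondences [CPT]. Gorsky and Neguţ conjectured symmetric group actions on Hall powers of objects similar to $\mathcal E_{\mathbf a}$ [GN2], and Bezrukavnikov, Losev and Ma proved a version of this [BLM]. We claim no priority for Section 4 or Corollary 1.4, and we prove what we need of them. The equivalences for intervals of slopes are, to our knowledge, new.

Several ingredients have earlier models.

- Proposition 3.2 extends the compatibility of product and coproduct in [PT2, Section 5].
- Lemma 4.2 adapts the degree estimates for shuffle algebras in [Ne].
- The object in Subsection 4.2 is a Koszul dual form of the flag complexes of [GN1, PT1].
- The shear functor is suggested by the five-term relation [GM] and by reflection functors for quiver Hecke algebras [Ka].

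An exchange of degree with weight, and of Hecke with Wilson operators, is also a feature of the Dolbeault Langlands conjectures for one-dimensional sheaves [PT3, To]. Theorem 1.1 is a zero-dimensional counterpart.

## 2. Preliminaries

### 2.1. Notations

Put $R(d)=\mathfrak g^{\oplus3}$. The entries of $X$ and $Y$ have cohomological degree $0$, and those of $Z$ have degree $2$. We set $\mathcal D(0,0)=D^b(BT)$ and include it in every $\mathcal D_I$.

A *twist* of an object is a shift of its tensor product with a character of $T$. We write $\operatorname{Hom}^*$ for the sum of the Hom spaces over all twists. Generation is always by twists, cones and direct summands. By (1.1), our categories are idempotent complete. Box products are taken over $BT$. The category $\mathcal D(\mathbf a_1)\boxtimes\mathcal D(\mathbf a_2)$ is the corresponding category of factorizations on $\mathcal X(d_1)\times\mathcal X(d_2)$, and it is generated by exterior products.

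The gradings contract $R(d)$ to the origin. Hence every object $A$ has a minimal model $A|_0\otimes\mathcal O$, where $A|_0$ is a finite-dimensional graded representation of $GL(V)\times T$ and the differential vanishes at $0$. We compute restrictions with this model.

The *support* of $A$ is the set of points of $W^{-1}(0)$ where the fiber of $A$ is not acyclic. It is a closed set of commuting triples, stable under conjugation and under scaling each matrix.

Invariant functions act centrally on $\mathcal D(d,v)$. Put $x=\operatorname{Tr}X/d$, define $y$ and $z$ similarly, and let $\mathcal R_n=\mathbb C[x,y,z]^{\otimes n}$. An object is *punctual* if the coefficients of $\det(t-X)-(t-x)^d$ act nilpotently on it, and likewise for $Y$ and $Z$.

### 2.2. Weights and paths

Let $T(d)$ be the diagonal torus, with Lie algebra $\mathfrak t$, and let $\beta_1,\dots,\beta_d$ be the weights of $V$. The positive roots are $\beta_i-\beta_j$ for $i<j$. Their sum is $2\rho$, and the simple roots are $\alpha_i=\beta_i-\beta_{i+1}$. The *path* of a weight $\chi$ is
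$$p_\chi(i)=\chi_1+\cdots+\chi_i-i(d-i),\qquad 0\le i\le d .$$
The paths of $A\in\mathcal D(d,v)$ are those of the weights of $A|_0$. They run from $(0,0)$ to $(d,v)$. Let $h_A$ be their pointwise maximum, and let $\Pi_A$ be the least concave function above $h_A$.

The weights of $A|_0$ are Weyl invariant. The description in [PT2, Lemma 2.2] therefore becomes
$$\mathbb S(d)_v=\{A\mid h_A(i)\le iv/d\ \text{ for all } i\}.$$

**Theorem 2.1** ([PT2, Theorem 3.1]). *If $\gcd(d,v)=1$, every object of $\mathbb S(d)_v$ is supported over the small diagonal of $\operatorname{Sym}^d\mathbb C^3$. In particular, it is punctual.*

### 2.3. The Hall product

Let $\mathfrak p\subset\mathfrak g$ preserve a subspace $V_1$ with quotient $V_2$. Let $G_{\mathfrak p}$ be the corresponding group, and put $\mathfrak n=\operatorname{Hom}(V_2,V_1)$. Using the maps
$$\mathcal X(d_1)\times\mathcal X(d_2)\xleftarrow{\ q\ }\mathfrak p^{\oplus3}/G_{\mathfrak p}\xrightarrow{\ p\ }\mathcal X(d),$$
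we define
$$A*B=m(A\boxtimes B)=p_*\big(q^*(A\boxtimes B)\otimes(\det\mathfrak n)^{-1}\big).$$
Under (1.1), this is the Hall product of $\mathbb C^2$, up to a twist depending only on $d_1d_2$ [PT2, Subsection 2.11].

The relative dualizing complex of $p$ is $(\det\mathfrak n)^{-2}$ with no twist. Indeed, the characters of $T$ cancel, and the degree of $Z$ cancels the relative dimension. Hence
$$\operatorname{Hom}^*(A*B,C)=H^*\big(\mathfrak p^{\oplus3}/G_{\mathfrak p},\ (A\boxtimes B)^\vee\otimes C\otimes(\det\mathfrak n)^{-1}\big).\tag{2.1}$$
The sequence $0\to V_1\to V\to V_2\to0$ gives a natural triangle
$$(A\otimes V)*B\to(A*B)\otimes V\to A*(B\otimes V).\tag{2.2}$$

Three elementary symmetries preserve the collection of quasi-BPS categories.

- The functor $-\otimes\det V$ preserves products and sends $(d,v)$ to $(d,v+d)$.
- Let $\sigma$ be pullback along $(X,Y,Z)\mapsto(-X^t,-Y^t,-Z^t)$, with inverse transpose on $GL(V)$. It reverses products and sends $(d,v)$ to $(d,-v)$.
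- Dualizing, followed by $Z\mapsto-Z$, is contravariant. It sends $(d,v)$ to $(d,-v)$, and it preserves the order of products by Grothendieck duality.

**Theorem 2.2** ([P1, Theorem 1.1], [P2, Corollary 3.3]). *If $\mu(\mathbf a_1)<\cdots<\mu(\mathbf a_k)$, the Hall product is fully faithful on $\boxtimes_i\mathbb S(\mathbf a_i)$. The images form the semiorthogonal decomposition (1.2).*

This decomposition is induced from one of $D^b(\mathcal X(d))$ defined by weights of $GL(V)$, so it holds with or without $T$ and the grading. By the third symmetry above, the theorem also holds for decreasing slopes.

### 2.4. Three standard lemmas

Let $\mathbb C^*$ act on a smooth projective variety $M$, and trivially on a smooth affine variety $S$. Let $\mathcal G$ be an equivariant factorization on $M\times S$ of a function on $S$. For a fixed component $F\subset M$, split its conormal bundle as $N^+\oplus N^-$ according to the signs of the weights. Put
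$$\mathcal G_F=\mathcal G|_{F\times S}\otimes(\det N^-)^{-1}[-\operatorname{rk}N^-].$$

**Lemma 2.3** (cf. [Te, Section 2]). *If every $\mathcal G_F$ has weights $\ge c$, then so does $R\Gamma(M,\mathcal G)$. Its part of weight $c$ has a finite filtration, natural in $\mathcal G$, whose pieces are the parts of weight $c$ of the $R\Gamma(F,\mathcal G_F)$.*

*Proof.* Filter by local cohomology along the Białynicki-Birula cells with conormal bundles $N^-$. Filter each piece further by the order of pole along the cell and the order of vanishing along $F$. The resulting pieces are
$$R\Gamma\big(F,\ \mathcal G_F\otimes\operatorname{Sym}^iN^+\otimes\operatorname{Sym}^j(N^-)^\vee\big).$$
Both $N^+$ and $(N^-)^\vee$ have positive weights. So the filtrations are finite in each weight, and only $i=j=0$ can contribute to weight $c$. ∎

The construction is equivariant for any connected group commuting with $\mathbb C^*$. The *width* $\operatorname{wd}$ of a nonzero finite-dimensional representation of a one-parameter group is its top weight minus its bottom weight.

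**Lemma 2.4.** *Let a one-parameter group act on a vector space $\Sigma$ with nonzero weights, and let $|\Sigma|$ be the sum of their absolute values. Let $K$ be an equivariant $2$-periodic complex of finite free modules whose support has $0$ as an isolated point. Let $H$ be the summand of its cohomology supported at $0$. Then*
$$\operatorname{wd}H^*(K|_0)=\operatorname{wd}H+|\Sigma|,$$
*and the top weights of $H$ and $H^*(K|_0)$ have the same multiplicity.*

*Proof.* The Koszul resolution of the origin gives a spectral sequence from $H\otimes\bigwedge^\bullet\Sigma^\vee$ to $H^*(K|_0)$. Its differentials preserve weights and change the exterior degree. Each of the two extreme weights occurs in only one exterior degree, so it survives. ∎

**Lemma 2.5.** *Let $G,A\in\mathcal D(\mathbf a)$, and suppose that $\operatorname{End}^*(G)$ is noetherian of finite global dimension. Then there is a triangle $A'\to A\to A''$ with $A'$ generated by $G$ and $\operatorname{Hom}^*(G,A'')=0$.*

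*Proof.* The module $\operatorname{Hom}^*(G,A)$ is finite over the invariant functions, hence over $\operatorname{End}^*(G)$. If it is projective, realize it by a summand $A'$ of a sum of twists of $G$. Otherwise, realize a surjection onto it from a free module. Taking the cone lowers the projective dimension, and we conclude by induction. ∎

## 3. The coproduct and the decomposition by slopes

### 3.1. Compatibility between the product and the coproduct

Let $\mathbf a_i=(d_i,v_i)$ and $C\in\mathcal D(\mathbf a_1+\mathbf a_2)$. Define $\Delta_{\mathbf a_1,\mathbf a_2}C$ to be the summand of central weights $(v_1,v_2)$ in
$$C|_{R(d_1)\times R(d_2)}\otimes(\det\mathfrak n)^{-1}.$$
Its pairs of paths are obtained by cutting in two those paths of $C$ that pass through $\mathbf a_1$.

**Lemma 3.1.** *Let $A_i\in\mathcal D(\mathbf a_i)$, and suppose $h_C(d_1)\le v_1$. There are natural isomorphisms*
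$$\operatorname{Hom}^*(A_1*A_2,C)\cong\operatorname{Hom}^*(A_1\boxtimes A_2,\Delta_{\mathbf a_1,\mathbf a_2}C),$$
$$\operatorname{Hom}^*(C,A_2*A_1)\cong\operatorname{Hom}^*(\Delta_{\mathbf a_1,\mathbf a_2}C,A_1\boxtimes A_2).$$
*All these spaces vanish if $h_C(d_1)<v_1$.*

*Proof.* The scalars of $GL(V_1)$ act on the fiber of the coefficients in (2.1) with weights $p_\chi(d_1)-v_1\le0$. They act on $\mathfrak n^\vee$ with weight $-1$. Thus nonconstant functions on $\mathfrak n^{\oplus3}$ and higher Lie algebra cochains of $\mathfrak n$ contribute no invariants. What remains is the first formula.

The space $\operatorname{Hom}^*(C,A_2*A_1)$ is the cohomology of $C^\vee\otimes(A_1\boxtimes A_2)\otimes\det\mathfrak n$ for the opposite parabolic. The same argument applies with the signs reversed. ∎

When a slope $\mu$ is fixed, we write $\Delta_j$ for the coproduct with $\mathbf a_2=(j,\mu j)$. It is zero if $\mu j\notin\mathbb Z$.

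**Proposition 3.2.**

1. *We have $h_{A*B}(i)\le\max_{i_1+i_2=i}\big(h_A(i_1)+h_B(i_2)\big)$.*
2. *Suppose that all slopes of $\Pi_A$ and $\Pi_B$ are at least $\mu$. Then $\Delta_j(A*B)$ has a natural finite filtration with pieces $\Delta_{j_1}A*\Delta_{j_2}B$ for $j_1+j_2=j$. Here the product is taken in each of the two factors.*

*Proof.* Write $V=V'\oplus V''$ with $\dim V''=j$, and let $\mathbb C^*$ scale $V''$. Put $\delta(V)=\det\operatorname{Hom}(V'',V')$. We have $A*B=R\Gamma(M,\mathcal G)$, where $M$ is the Grassmannian of subspaces $V_1$ and $\mathcal G$ is pushed forward from the bundle with fibers $\mathfrak p^{\oplus3}$. We restrict to $S=R(d-j)\times R(j)$ and apply Lemma 2.3.

On a fixed component $F$ we have $V_i=V_i'\oplus V_i''$, and
$$N^+=\operatorname{Hom}(V_2',V_1''),\qquad N^-=\operatorname{Hom}(V_2'',V_1').$$
The bundle $\mathfrak p^{\oplus 3}$ meets $F\times S$ in the product of the Hall correspondences for $V'$ and $V''$. The excess conormal bundle is $(N^+\oplus N^-)^{\oplus3}$. So $\mathcal G|_{F\times S}$ is filtered by the pushforwards of $(A\boxtimes B)\otimes(\det\mathfrak n)^{-1}$ tensored with the shifted exterior powers of this bundle.

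The part of lowest weight in the exterior algebra is $(\det N^-)^3$. It has trivial $T$-character. Its total shift is $[\operatorname{rk}N^-]$, because one of the three copies has degree $2$. This cancels the shift in $\mathcal G_F$. The determinants satisfy
$$(\det\mathfrak n)^{-1}(\det N^-)^2\,\delta(V)^{-1}=(\det\mathfrak n')^{-1}(\det\mathfrak n'')^{-1}\,\delta(V_1)^{-1}\delta(V_2)^{-1},$$
where $\mathfrak n'=\operatorname{Hom}(V_2',V_1')$ and $\mathfrak n''=\operatorname{Hom}(V_2'',V_1'')$. The right side is exactly the line bundle that occurs in a product of coproducts.

If $A$ has weight $v_1$, then $\mathbb C^*$ acts on the restriction of $A\otimes\delta(V_1)^{-1}$ with weights $v_1-p_\chi(\dim V_1')$. The same holds for $B$. The weight bound in Lemma 2.3 now gives (1), and its filtration in weight $\mu j$ gives (2). ∎

### 3.2. Polygons

A *polygon* $\gamma$ is a sequence $\mathbf a_1,\dots,\mathbf a_k$ of vectors with positive lengths and strictly decreasing slopes. We identify it with the concave function that has these edges. Let $\mathbb S_\gamma$ be the image of the product $\mathbb S(\mathbf a_1)*\cdots*\mathbb S(\mathbf a_k)$, and let $\mathbb S^\gamma$ be the image of the product in the reverse order. By Theorem 2.2, each of the two families is a semiorthogonal decomposition.

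**Lemma 3.3.**

1. *$\operatorname{Hom}^*(\mathbb S_\gamma,\mathbb S_{\gamma'})=0$ unless $\gamma\le\gamma'$, and $\operatorname{Hom}^*(\mathbb S_\gamma,\mathbb S^{\gamma'})=0$ unless $\gamma=\gamma'$.*
2. *In either decomposition, the nonzero components of an object $C$ have $\gamma\le\Pi_C$.*
3. *An object $C$ lies in $\mathcal D_I$ if and only if all slopes of $\Pi_C$ lie in $I$. The category $\mathcal D_I$ is generated by the $\mathbb S_\gamma$ with slopes in $I$, and it is closed under $*$.*

*Proof.* By Proposition 3.2(1), objects of $\mathbb S_\gamma$ and of $\mathbb S^\gamma$ have $\Pi\le\gamma$. Apply Lemma 3.1 at each vertex of $\gamma$. It shows that $\operatorname{Hom}^*(\mathbb S_\gamma,C)$ and $\operatorname{Hom}^*(C,\mathbb S^\gamma)$ vanish unless $\gamma\le\Pi_C$. This proves (1).

Let $\gamma$ be maximal among the polygons for which the component $C_\gamma\in\mathbb S_\gamma$ is nonzero. Then $\operatorname{Hom}^*(C_\gamma,C)=\operatorname{End}^*(C_\gamma)\ne0$, so $\gamma\le\Pi_C$. The dual argument treats $\mathbb S^\gamma$. This proves (2), and (3) follows from it and Proposition 3.2(1). ∎

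The same proof applies to each factor of a box product. In particular, $\Delta_j$ sends $\mathcal D_{\ge\mu}$ to $\mathcal D_{\ge\mu}\boxtimes\mathbb S(j)_{\mu j}$. For $j>0$ it kills $\mathcal D_{>\mu}$.

**Lemma 3.4.** *The inclusion $\mathcal D_{>\mu}\subset\mathcal D_{\ge\mu}$ has a left adjoint $\operatorname{pr}$. For $A,C\in\mathcal D_{\ge\mu}$ the following hold.*

1. *$\operatorname{pr}(A*C)\cong\operatorname{pr}(A*\operatorname{pr}C)$. In particular, this vanishes if $C\in\mathbb S(j)_{\mu j}$ with $j>0$.*
2. *The object $C$ has a functorial finite filtration with pieces $m\big((\operatorname{pr}\boxtimes\mathrm{id})\Delta_jC\big)$ for $j\geq0$. The last quotient is $\operatorname{pr}C$.*

*Proof.* Let $\mathcal N_j$ be generated by the $\mathbb S_\gamma\subset\mathcal D_{\ge\mu}$ whose edge of slope $\mu$ has length $j$. By Lemma 3.3, these form a semiorthogonal decomposition with $\mathcal N_0=\mathcal D_{>\mu}$ and $\operatorname{Hom}^*(\mathcal N_i,\mathcal N_j)=0$ for $i>j$. This gives $\operatorname{pr}$.

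By Lemma 3.1, $\operatorname{pr}$ kills every product whose last factor lies in $\mathbb S(j)_{\mu j}$ with $j>0$. These products generate its kernel, which is therefore a left ideal. This proves (1).

For $B\in\mathcal D_{>\mu}$ and $M\in\mathbb S(i)_{\mu i}$, Proposition 3.2 gives $\Delta_j(B*M)\cong(B\boxtimes1)*\Delta_jM$. So $(\operatorname{pr}\boxtimes\mathrm{id})\Delta_j$ kills $\mathcal N_i$ for $i\ne j$. For $i=j$ it gives $\Delta_jm\cong\mathrm{id}$ on $\mathcal D_{>\mu}\boxtimes\mathbb S(j)_{\mu j}$. Since $\Delta_j$ is right adjoint to $m$, the functor $m$ is an equivalence from this category to $\mathcal N_j$, with inverse $\Delta_j$. This proves (2). ∎

### 3.3. Commutation away from the diagonal

**Lemma 3.5.** *Let $f$ be the resultant of the characteristic polynomials of $X$ on $V_1$ and on $V_2$, acting on $A\boxtimes B$. Up to a twist, there is an isomorphism*
$$\operatorname{Hom}^*(A*B,C)[f^{-1}]\cong\operatorname{Hom}^*(B*A,C)[f^{-1}],$$
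*natural in $A$, $B$ and $C$. The same holds for $Y$ or $Z$ in place of $X$.*

*Proof.* Write $\mathfrak g=\mathfrak n_-\oplus\mathfrak l\oplus\mathfrak n_+$, with $\mathfrak n_+=\mathfrak n$ and $\mathfrak p_\pm=\mathfrak l\oplus\mathfrak n_\pm$. Where $f\ne0$, a unique element of the unipotent radical conjugates $X\in\mathfrak p_\pm$ into $\mathfrak l$. By (2.1), the two sides are therefore the Levi invariants in the cohomology of
$$(A\boxtimes B)^\vee\otimes C\otimes\mathcal O_{S_\pm}\otimes(\det\mathfrak n)^{\mp1},\qquad S_\pm=\mathfrak l_f\times\mathfrak p_\pm^{\oplus2}\subset\mathfrak l_f\times\mathfrak g^{\oplus2}.$$
Here $\mathcal O_{S_\pm}$ is regarded as a factorization of $-\operatorname{Tr}X([Y_+,Z_-]+[Y_-,Z_+])$. Since $f$ is invertible, this function is a perfect pairing between $\mathfrak n_+^{\oplus2}$ and $\mathfrak n_-^{\oplus2}$. Its Koszul factorization resolves both $\mathcal O_{S_+}$ and a twist of $\mathcal O_{S_-}\otimes(\det\mathfrak n)^2$. ∎

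## 4. Generators of quasi-BPS categories

For $\mathbf a=(d,v)$, put
$$k_i=\lfloor iv/d\rfloor-\lfloor(i-1)v/d\rfloor,\qquad k=\sum k_i\beta_i,\qquad E_{\mathbf a}=E_{k_1}*\cdots*E_{k_d}.$$
The path of $k+2\rho$ is $i\mapsto\lfloor iv/d\rfloor$, the highest path allowed in $\mathbb S(\mathbf a)$. For primitive $\mathbf a$, define $\mathcal E_{\mathbf a}$ to be the component of $E_{\mathbf a}$ in $\mathbb S(\mathbf a)$, with respect to the decomposition by the $\mathbb S_\gamma$. For $A\in\mathbb S(\mathbf a)$, Lemmas 3.3 and 3.1 give
$$\operatorname{Hom}^*(\mathcal E_{\mathbf a},A)=\operatorname{Hom}^*(E_{\mathbf a},A)=H^*\big((A|_{\mathfrak t^{\oplus3}})_{k+2\rho}\big).\tag{4.1}$$
We prove the next theorem in Subsection 4.3.

**Theorem 4.1.** *Let $\mathbf a$ be primitive and $n\ge1$. The object $\mathcal E_{\mathbf a}^{*n}$ generates $\mathbb S(n\mathbf a)$, and*
$$\operatorname{End}^*(\mathcal E_{\mathbf a}^{*n})=\bigoplus_{w\in\mathfrak S_n}\mathcal R_n\,u_w$$
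*is free over $\mathcal R_n$. Here $u_w$ is a unit of degree zero, and $u_w\phi=w(\phi)u_w$ for $\phi\in\mathcal R_n$.*

### 4.1. The support of interior objects

In this subsection and the next, $(d,v)$ is arbitrary. We call $A\in\mathbb S(d)_v$ *interior* if $h_A(i)<iv/d$ for $0<i<d$. If $\gcd(d,v)=1$, every object is interior. Let $e$ be the matrix with ones just below the diagonal and zeros elsewhere.

**Lemma 4.2.** *Let $A\ne0$ be interior. Then $(0,0,e)$ lies in its support. If $Z$ is regular and $(0,0,Z)$ lies in its support, then $Z$ has only one eigenvalue.*

*Proof.* Among the $Z$ with $(0,0,Z)\in\operatorname{Supp}A$, let $Z_0$ be any one whose conjugacy class has maximal dimension. It suffices to show that $Z_0$ is a single Jordan block. The first assertion then follows by scaling and taking a limit.

Suppose instead that $Z_0$ preserves a decomposition $V=V'\oplus V''$, with dimensions $d',d''>0$. Let $\mathbb C^*$ scale $V'$. In the sum $\mathfrak g^+\oplus\mathfrak g^-$ of the nonzero weight spaces, choose graded complements $\mathfrak m$ to the kernel and $\mathfrak s$ to the image of $\operatorname{ad}Z_0$. Put
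$$\Sigma'=\mathfrak m\times\{0\}\times(Z_0+\mathfrak s).$$
The potential vanishes on $\Sigma'$, and $|\Sigma'|=2d'd''$.

We claim that $(0,0,Z_0)$ is isolated in $\Sigma'\cap\operatorname{Supp}A$. Near this point, $\operatorname{ad}Z$ is injective on $\mathfrak m$, so points of the support have $X=0$. If the claim fails, the support contains an invariant irreducible subvariety $M\subset\mathfrak s$ of positive dimension through $0$. The fibers of $M\to M/\!/\mathbb C^*$ have positive dimension. Hence $M$ contains a nonzero element $s$ of $\mathfrak s^+$ or $\mathfrak s^-$.

The matrix $Z_0+s$ degenerates to $Z_0$ under conjugation. It is not conjugate to $Z_0$, since otherwise the line $Z_0+\mathbb Cs$ would lie in the orbit of $Z_0$ and $s$ would be tangent to that orbit. So its orbit has larger dimension, contrary to the choice of $Z_0$. This proves the claim.

By Lemma 2.4, the cohomology of the fiber at $(0,0,Z_0)$ has width at least $2d'd''$. Its weights are among those of $A|_0$. As $A$ is interior, these differ from $d'v/d$ by less than $d'd''$. This is a contradiction. ∎

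### 4.2. A test object

Let $\mathfrak u$ be the space of strictly upper triangular matrices, and let $G_{\mathfrak b}$ be the upper triangular group. Let $\mathfrak h$ be the space of traceless matrices that vanish below the first subdiagonal. Put
$$L=\mathbb C^3\oplus(\mathfrak u\oplus\mathfrak u\oplus\mathfrak h)\subset R(d),$$
where $\mathbb C^3$ consists of the scalar triples. The potential vanishes on $L$. Let $\mathcal C$ be the pushforward along $L/G_{\mathfrak b}\to\mathcal X(d)$ of the line bundle of weight
$$\psi=k-2\rho+\textstyle\sum_i\alpha_i .$$
It is pulled back from the space of traceless triples.

Let $\ell$ be the following rational cocharacter of $T(d)\times T$. It pairs with each root by its height and with $\det V$ by zero, and it scales $X,Y,Z$ with weights $-\frac12,-\frac12,1$. In the rest of this section, widths are taken with respect to $\ell$. Put
$$r=\langle\ell,2\rho\rangle,\qquad c_i=iv/d-\lfloor iv/d\rfloor\in[0,1).$$
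Then $k=\frac vd\sum\beta_i-\sum c_i\alpha_i$.

**Lemma 4.3.** *We have $\mathcal C\in\mathbb S(d)_v$ and $\operatorname{wd}(\mathcal C|_0)\le2r+d-1$. The top $\ell$-weight of $\mathcal C|_0$ has multiplicity one, and its $T(d)$-weight is $k+2\rho$.*

*Proof.* The Koszul resolution gives a spectral sequence converging to $\mathcal C|_0$ from
$$H^*\big(GL(V)/G_{\mathfrak b},\ \textstyle\bigwedge^\bullet(R(d)/L)^\vee\otimes\psi\big).$$
The weights of $(R(d)/L)^\vee$ are as follows. Each of $X$ and $Y$ contributes the positive roots and $d-1$ zeros, with additional $\ell$-weight $\frac12$. The matrix $Z$ contributes the nonsimple positive roots, with additional $\ell$-weight $-1$.

If $\xi$ is a weight of the coefficients, then $\xi-\rho-\frac vd\sum\beta_i$ lies in $\sum_{\alpha>0}[-\frac32,\frac32]\alpha$. This polytope is the convex hull of the Weyl orbit of $3\rho$. By Bott's theorem, every highest weight in the cohomology is at most $2\rho+\frac vd\sum\beta_i$ in the dominance order. Thus $\mathcal C\in\mathbb S(d)_v$.

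Next apply Lemma 2.3 to multiples of $\pm\ell$. The fixed points are indexed by $w\in\mathfrak S_d$. The cotangent weights at $w$ are $b_\alpha=\langle\ell,w\alpha\rangle$ for $\alpha>0$. Put $b_i=b_{\alpha_i}$. We have
$$\textstyle\sum_{\alpha>0}|b_\alpha|=r,\qquad\langle\ell,w\psi\rangle=-\sum_{\alpha>0}b_\alpha+\sum_i(1-c_i)b_i .$$
Write $t_+=\max(t,0)$ and $t_-=\min(t,0)$. Every nonzero integer $b$ satisfies
$$2(b+\tfrac12)_\pm+(b-1)_\pm-b_\pm=2b_\pm .$$
Sum this over the positive roots and remove the terms $(b_i-1)_\pm$, since $Z$ contributes no simple roots. We find that the contribution of $w$ has weights between
$$-r+\sum_i\big(\max(b_i,1)-c_ib_i\big)\qquad\text{and}\qquad r+d-1+\sum_i\big(\min(b_i,1)-c_ib_i\big).$$
The left expression is at least $-r+\sum(1-c_i)$. The right expression is at most $r+d-1+\sum(1-c_i)$. This bounds the width.

The second bound is strict if some $b_i$ is negative, which is the case for every $w\ne1$. For $w=1$, all weights of $(R(d)/L)^\vee$ are positive, so the bound is attained exactly once. That weight survives in the spectral sequence. Its $T(d)$-component is $\psi+(6\rho-\sum\alpha_i)-2\rho=k+2\rho$. ∎

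Let $\mathfrak c\subset\mathfrak u$ consist of the matrices supported in the first row, and put
$$\Sigma=\mathfrak u\times\mathfrak u\times(e+\mathfrak c).$$
The cocharacter $\ell$ fixes $(0,0,e)$. Its weights on $\Sigma$ are $\operatorname{ht}\alpha-\frac12$, twice for each $\alpha>0$, together with $2,\dots,d$. Hence $|\Sigma|=2r+d-1$.

**Lemma 4.4.** *For $A\in\mathbb S(d)_v$ we have $\operatorname{Hom}^*(\mathcal C,A)\cong H^*(A|_{\mathbb C^3\times\Sigma})$. If $A$ is nonzero and interior, then this space is nonzero, $H^*(A|_\Sigma)$ is nonzero and finite-dimensional, and*
$$\operatorname{wd}(A|_0)\ge\operatorname{wd}H^*(A|_\Sigma)+2r+d-1 .$$
*If equality holds, the multiplicity of the top weight in $H^*(A|_\Sigma)$ is at most that of the top weight in $A|_0$.*

*Proof.* For a weight $k'$, put $Q(k')=R\Gamma(L/G_{\mathfrak b},A\otimes(-k'-2\rho))$. By Grothendieck duality, $Q(k)$ computes $\operatorname{Hom}^*(\mathcal C,A)$ up to a twist.

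The entry $Z_{i+1,i}$ is a semi-invariant function on $L$ of weight $\alpha_i$. Multiplication by it gives a map $Q(k')\to Q(k'+\alpha_i)$, whose cone is computed on the hyperplane $Z_{i+1,i}=0$. The weights of the functions on this hyperplane, and those of $\mathfrak u^\vee$, have nonpositive $i$-th partial sums. So the cone vanishes unless $h_A(i)\ge k'_1+\cdots+k'_i+1$. This inequality fails for all $k'\in k+\sum\mathbb Z_{\ge0}\alpha_j$.

Passing to the limit, we may invert all the $Z_{i+1,i}$. On the resulting open subset of $\mathfrak h$, the group $G_{\mathfrak b}/\mathbb C^*$ acts freely, and the companion matrices $e+\mathfrak c$ form a slice. This proves the first formula.

By freeness, no nonzero element of $\mathfrak u$ commutes with a point of $e+\mathfrak c$. Together with Lemma 4.2, this shows that the support of a nonzero interior object meets $\Sigma$ exactly in $(0,0,e)$. The remaining assertions follow from Lemma 2.4, because the cohomology of the fiber at that point is a subquotient of $A|_0$. ∎

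### 4.3. Proof of Theorem 4.1

Write $\mathcal E=\mathcal E_{\mathbf a}$.

*Step 1: the case $n=1$.* The object $\mathcal C$ is interior. By Lemmas 4.3 and 4.4, $H^*(\mathcal C|_\Sigma)$ has width zero and dimension one. Since $\mathcal C$ is pulled back from traceless triples, $\operatorname{End}^*(\mathcal C)=\mathcal R_1$. Lemmas 2.5 and 4.4 then show that $\mathcal C$ generates $\mathbb S(\mathbf a)$.

We now identify $\mathcal C$ with $\mathcal E$. Let $\mathfrak t_0\subset\mathfrak t$ be the traceless part. By (4.1),
$$\operatorname{Hom}^*(\mathcal E,\mathcal C)=\mathcal R_1\otimes N,\qquad N=H^*\big((\mathcal C|_{\mathfrak t_0^{\oplus3}})_{k+2\rho}\big).$$
The space $N$ is nonzero by Lemma 4.3, and finite-dimensional by Theorem 2.1.

The longest Weyl element preserves $T$-weights and negates $\langle\ell,k+2\rho\rangle$. Also $\sum c_i=(d-1)/2$, by coprimality. Hence the weight space $(\mathcal C|_0)_{k+2\rho}$ has width at most
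$$2r+d-1-2\langle\ell,k+2\rho\rangle=2(d-1)=|\mathfrak t_0^{\oplus3}| .$$
Its top weight has multiplicity one, so $\dim N=1$ by Lemma 2.4. After twisting $\mathcal C$, a generator of $N$ gives a map $\mathcal E\to\mathcal C$ that induces an isomorphism on $\operatorname{Hom}^*(-,\mathcal C)$. As $\mathcal C$ generates, this map is an isomorphism.

*Step 2: the algebra $\mathcal A_n=\operatorname{End}^*(\mathcal E^{*n})$.* Take $\mu=\mu(\mathbf a)$, so that $\Delta_j\mathcal E=0$ for $0<j<d$. Apply Lemma 3.1 and Proposition 3.2 repeatedly. The complex computing $\mathcal A_n$ acquires a filtration with one piece for each $w\in\mathfrak S_n$. The cohomology of that piece is the bimodule $\mathcal R_n$ with its right action twisted by $w$.

The connecting maps are bimodule maps, so they vanish. Thus $\mathcal A_n$ is a free left $\mathcal R_n$-module of rank $n!$. Put
$$\mathcal A^w=\{u\in\mathcal A_n\mid u\phi=w(\phi)u\text{ for all }\phi\in\mathcal R_n\}.$$
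This module has rank one and is the kernel of a map of finite free modules. It is therefore reflexive, hence free. The map $\bigoplus\mathcal A^w\to\mathcal A_n$ is an isomorphism away from the diagonals of $(\mathbb C^3)^n$. These have codimension three, so it is an isomorphism everywhere. Any unit of $\mathcal A_n$ lying in $\mathcal A^w$ generates $\mathcal A^w$.

For $n=2$, let $u$ be a homogeneous generator of $\mathcal A^{(12)}$, so that $u^2\in\mathcal R_2$. The resultant $f$ acts on $\mathcal E\boxtimes\mathcal E$ by $\pm(x_1-x_2)^{d^2}$. Lemma 3.5 gives an automorphism of the left module $\mathcal A_2[f^{-1}]$ that interchanges the two right actions of $\mathcal R_1$. It is right multiplication by a unit in $\mathcal A^{(12)}[f^{-1}]$. So $u^2$ divides a power of $x_1-x_2$.

In the same way, $u^2$ divides a power of $y_1-y_2$. It is therefore a nonzero constant, and $u$ is a unit of degree zero. For general $n$, products of copies of $u$ give the units $u_w$.

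*Step 3: generation for $n\ge2$.* We use induction on $n$. The algebra $\mathcal A_n$ is a crossed product of $\mathcal R_n$ with a finite group, so Lemma 2.5 applies to $\mathcal E^{*n}$.

Let $A\in\mathbb S(n\mathbf a)$. By Lemma 3.1 and induction, $\operatorname{Hom}^*(\mathcal E^{*n},A)=0$ if and only if $\Delta_jA=0$ for $0<j<nd$. This says that $A$ is interior. In that case Lemma 3.1 also gives $\operatorname{Hom}^*(A,\mathcal E^{*n})=0$. Hence $\mathbb S(n\mathbf a)$ is the orthogonal sum of the category generated by $\mathcal E^{*n}$ and the category of interior objects.

Suppose that there is a nonzero interior object. By Lemma 4.4, the test object $\mathcal C$ for $n\mathbf a$ then has a nonzero interior summand $\mathcal C'$. By Lemmas 4.3 and 4.4, $\mathcal C'|_0$ and $\mathcal C|_0$ have the same width. So $\mathcal C'|_0$ contains the top weight of $\mathcal C|_0$. The path of this weight passes through $\mathbf a$, which is impossible for an interior object. ∎

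### 4.4. Commutators

**Proposition 4.5.** *Let $\mathbf a,\mathbf b$ have positive lengths, with $|\det(\mathbf a,\mathbf b)|=1$ and $\mu(\mathbf a)>\mu(\mathbf b)$. Then*
$$\operatorname{Hom}(\mathcal E_{\mathbf a}*\mathcal E_{\mathbf b},\ \mathcal E_{\mathbf b}*\mathcal E_{\mathbf a})=\mathbb C .$$
*The cone of a nonzero map is $\mathcal E_{\mathbf a+\mathbf b}$. The cone of the zero map is not punctual.*

*Proof.* Take $\mu=\mu(\mathbf b)$. Proposition 3.2 gives $\Delta_{\mathbf a,\mathbf b}(\mathcal E_{\mathbf b}*\mathcal E_{\mathbf a})=\mathcal E_{\mathbf a}\boxtimes\mathcal E_{\mathbf b}$. So the Hom space is the part of $\mathcal R_2$ of degree zero and trivial $T$-character, which is $\mathbb C$.

The only polygon strictly below $(\mathbf a,\mathbf b)$ is the chord. By Lemmas 3.3 and 3.4, the cone of a nonzero map is thus the component of $\mathcal E_{\mathbf b}*\mathcal E_{\mathbf a}$ in $\mathbb S(\mathbf a+\mathbf b)$.

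The triangle with vertices $0,\mathbf b,\mathbf a+\mathbf b$ contains no other lattice points. Hence $E_{\mathbf a+\mathbf b}=E_{\mathbf b}*E_{\mathbf a}$, and $\Delta_{\mathbf b,\mathbf a}C$ lies in $\mathbb S(\mathbf b)\boxtimes\mathbb S(\mathbf a)$ for every $C\in\mathbb S(\mathbf a+\mathbf b)$. Lemma 3.1 now gives
$$\operatorname{Hom}^*(\mathcal E_{\mathbf b}*\mathcal E_{\mathbf a},C)=\operatorname{Hom}^*(E_{\mathbf b}\boxtimes E_{\mathbf a},\Delta_{\mathbf b,\mathbf a}C)=\operatorname{Hom}^*(\mathcal E_{\mathbf a+\mathbf b},C).$$
This identifies the cone.

Finally, $\det(t-X)$ acts on $\mathcal E_{\mathbf a}*\mathcal E_{\mathbf b}$ as a product of positive powers of $t-x_1$ and $t-x_2$. The endomorphism ring $\mathcal R_2$ is reduced, so this object is not punctual. ∎

## 5. The shear functor and the duality

In this section $\mu=0$, so $\operatorname{pr}$ is the projection $\mathcal D_{\ge0}\to\mathcal D_{>0}$. In Subsection 5.1 we construct a summand $\Lambda^n$ of $E^{*n}$. For $A\in\mathcal D_{>0}$ we then put
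$$\mathsf H^{(n)}A=\operatorname{pr}(\Lambda^n*A),\qquad\mathsf H=\mathsf H^{(1)}.$$
Let $U(d,v)=(d+v,v)$.

**Theorem 5.1.** *Let $\mathbf a=(d,v)$ with $d,v>0$. On $\mathcal D_{>0}(\mathbf a)$ we have $\mathsf H^{(n)}=0$ for $n>v$, and*
$$\Phi=\mathsf H^{(v)}\colon\mathcal D_{>0}(\mathbf a)\to\mathcal D_{(0,1)}(U\mathbf a)$$
*is an equivalence. It takes $\mathbb S(\mathbf a)$ onto $\mathbb S(U\mathbf a)$, and $\mathcal E_{\mathbf a}$ to $\mathcal E_{U\mathbf a}$ when $\mathbf a$ is primitive. There are natural isomorphisms $\Phi(A*B)\cong\Phi A*\Phi B$ and $\Phi\mathsf H\cong\mathsf H\Phi$, and a natural triangle*
$$E_1*\Phi A\to\Phi A*E_1\to\Phi(A\otimes V).\tag{5.1}$$

### 5.1. Exterior powers of $E$

Tensoring with $V$ raises the endpoint of a path by one, and raises every other point by at most one. So it preserves $\mathcal D_{\ge0}$ and $\mathcal D_{>0}$. Let $A\in\mathcal D_{\ge0}$ and $M\in\mathbb S(j)_0$ with $j>0$. Then (2.2) and Lemma 3.4(1) give
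$$\operatorname{pr}\big((A*M)\otimes V\big)\cong\operatorname{pr}\big(A*\operatorname{pr}(M\otimes V)\big).\tag{5.2}$$
In particular, Proposition 4.5 shows that $\operatorname{pr}(E^{*2}\otimes V)=\operatorname{pr}(E*E_1)=\mathcal E_{(2,1)}$.

Let $s\in\operatorname{End}(E^{*2})$ be the scalar multiple of $u_{(12)}$ that acts on this object as the identity. Then $s^2=1$. Let $s_i$ be the endomorphism of $E^{*n}$ given by $s$ in the places $i$ and $i+1$.

**Lemma 5.2.** *The $s_i$ define an action of $\mathfrak S_n$ on $E^{*n}$.*

*Proof.* Distant $s_i$ commute. By Theorem 4.1, $s_1s_2s_1=c\,s_2s_1s_2$ on $E^{*3}$ for some scalar $c$. We must show that $c=1$.

Let $K_n$ be the structure sheaf of $\{Z=0\}\subset\mathcal X(n)$. It is represented by the Koszul factorization $\bigwedge^\bullet\mathfrak g^\vee\otimes\mathcal O$. This model shows that $K_n\in\mathbb S(n)_0$, and that $\Delta_jK_n$ is a twist of $K_{n-j}\boxtimes K_j$. By Lemma 3.1, $M_n=\operatorname{Hom}^*(E^{*n},K_n)$ is a nonzero cyclic $\mathcal R_n$-module, and
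$$M_2\otimes M_1\cong M_3\cong M_1\otimes M_2 .$$
The homogeneous generator of $M_n$ is unique up to a scalar, so $s$ acts on the generator of $M_2$ by a sign. Both $s_1$ and $s_2$ act on the generator of $M_3$ by this sign. Hence $c=1$. ∎

Let $\Lambda^n$ be the image of the antisymmetrizer $\epsilon_n\in\mathbb C[\mathfrak S_n]$ on $E^{*n}$.

**Lemma 5.3.** *For $n\geq1$ we have*
$$\Lambda^n*E\cong E*\Lambda^n,\qquad\Delta_j\Lambda^n\cong\Lambda^{n-j}\boxtimes\Lambda^j,\qquad\Lambda^n\otimes V\cong E_1*\Lambda^{n-1}.$$

*Proof.* The first two objects are the images of conjugate idempotents in $\mathbb C[\mathfrak S_{n+1}]$.

The projection $\Lambda^{n-j}*\Lambda^j\to\Lambda^n$ is adjoint to a map $\Lambda^{n-j}\boxtimes\Lambda^j\to\Delta_j\Lambda^n$. On morphisms from the generator $E^{*(n-j)}\boxtimes E^{*j}$, this map induces the bijection $(\epsilon_{n-j}\otimes\epsilon_j)\mathcal R_n\to\epsilon_n\mathcal R_n$. So it is an isomorphism.

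By the choice of $s$, we have $\operatorname{pr}(\Lambda^2\otimes V)=0$. For $i\ge2$, the object $\Lambda^i$ is a summand of $E^{*(i-2)}*\Lambda^2$, so (5.2) gives $\operatorname{pr}(\Lambda^i\otimes V)=0$. Now restrict $V$ to $V'\oplus V''$. The summand $V''$ raises the second central weight, so it does not contribute to $\Delta_j$. Therefore
$$\Delta_j(\Lambda^n\otimes V)\cong(\Lambda^{n-j}\otimes V)\boxtimes\Lambda^j .$$
In the filtration of Lemma 3.4(2), only the piece $j=n-1$ is nonzero. It equals $E_1*\Lambda^{n-1}$. ∎

### 5.2. Hecke operators

**Proposition 5.4.** *Let $A,B\in\mathcal D_{>0}$ and $n\geq1$.*

1. *The functor $\mathsf H^{(n)}$ is a summand of $\mathsf H^n$, and $\mathsf H^{(n)}\mathsf H\cong\mathsf H\mathsf H^{(n)}$.*
2. *The object $\mathsf H^{(n)}(A*B)$ has a natural filtration with pieces $\mathsf H^{(n-j)}A*\mathsf H^{(j)}B$.*
3. *If $\mathsf H^{(n)}A=0$, there is a natural triangle*
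$$E_1*\mathsf H^{(n-1)}A\to\mathsf H^{(n-1)}A*E_1\to\mathsf H^{(n)}(A\otimes V).$$

*Proof.* Part (1) follows from Lemmas 3.4(1) and 5.3.

By Proposition 3.2 and Lemma 5.3, we have $\Delta_j(\Lambda^n*A)\cong(\Lambda^{n-j}*A)\boxtimes\Lambda^j$. By Lemma 3.4(2), the object $\Lambda^n*A$ thus has a natural filtration with pieces
$$\mathsf H^{(n-j)}A*\Lambda^j .\tag{5.3}$$
For $n=1$ this is the triangle in Subsection 1.3. Multiplying on the right by $B$ and applying $\operatorname{pr}$ gives (2).

For (3), apply $\operatorname{pr}$ to the triangle
$$(\Lambda^n\otimes V)*A\to(\Lambda^n*A)\otimes V\to\Lambda^n*(A\otimes V).$$
By Lemma 5.3, the first term becomes $E_1*\mathsf H^{(n-1)}A$. We compute the middle term from (5.3). The piece $j=0$ vanishes by assumption. By (5.2), the pieces $j\ge2$ contribute zero and the piece $j=1$ contributes $\mathsf H^{(n-1)}A*E_1$. ∎

**Lemma 5.5.** *Let $A\in\mathcal D_{>0}(d,v)$ be punctual, with $d>0$. Then $\mathsf H^{(n)}A$ is punctual, and its endomorphism $\mathsf H^{(n)}(x)-x$ is nilpotent. The same holds for $y$ and $z$.*

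*Proof.* First let $n=1$. The invariant functions on $R(1)\times R(d)$ act on $E*A$, and hence on $\mathsf HA$. By Lemma 3.5,
$$\operatorname{End}^*(\mathsf HA)[f^{-1}]=\operatorname{Hom}^*(E*A,\mathsf HA)[f^{-1}]\cong\operatorname{Hom}^*(A*E,\mathsf HA)[f^{-1}]=0 .$$
So $f$ acts nilpotently on $\mathsf HA$.

Let $x_E$ and $x_A$ be the functions $x$ of the two factors. As $A$ is punctual, $f=\pm(x_E-x_A)^d$ modulo nilpotents. Hence $x_E-x_A$ is nilpotent on $\mathsf HA$. The characteristic polynomial of $X$ on a Hall product is the product of those on the factors. It therefore equals $(t-x_A)^{d+1}$ modulo nilpotents. This proves the case $n=1$.

Iterating gives the assertion for $\mathsf H^n$. The nilpotent differences that arise commute, because $x$ is central. We conclude by Proposition 5.4(1). ∎

### 5.3. Proof of Theorem 5.1

We use the following fact about Farey neighbors twice. Every primitive vector $(d,v)$ with $d,v\ge2$ is a sum $\mathbf b+\mathbf b'$ of vectors with positive coordinates and $|\det(\mathbf b,\mathbf b')|=1$.

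*Step 1: vanishing.* Consider the objects $A\in\mathcal D_{>0}$ such that $\mathsf H^{(n)}A=0$ whenever $n$ exceeds the weight of $A$. In each degree they form a thick subcategory. By Proposition 5.4, this class is closed under $\mathsf H$, under $*$ and under $-\otimes V$.

It contains $E_1$. Indeed, for $n\ge2$, formula (5.2) and Lemma 5.3 give
$$\mathsf H^{(n)}E_1\cong\operatorname{pr}\big((\Lambda^n*E)\otimes V\big)\cong\operatorname{pr}\big((E*\Lambda^n)\otimes V\big)=0 .$$
So it contains $\mathcal E_{(1,v)}=E_1\otimes V^{\otimes(v-1)}$. It also contains $\mathcal E_{(d,1)}$, which equals $\mathsf H^{d-1}E_1$ by Proposition 4.5. By Proposition 4.5 and induction on Farey neighbors, it contains every $\mathcal E_{\mathbf a}$ of positive slope. Their products generate $\mathcal D_{>0}$ by Theorem 4.1, so the vanishing holds.

Proposition 5.4 now yields the two isomorphisms and the triangle (5.1). In particular, only one piece of the filtration in part (2) is nonzero.

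*Step 2: $\Phi\mathcal E_{\mathbf a}\cong\mathcal E_{U\mathbf a}$.* For $\mathbf a=(d,1)$ this was seen in Step 1. For every primitive $\mathbf a$, the object $\Phi\mathcal E_{\mathbf a}$ is punctual by Lemma 5.5.

For $\mathbf a=(1,v+1)$, induction and (5.1) present $\Phi\mathcal E_{\mathbf a}$ as the cone of a map
$$\mathcal E_{(1,1)}*\mathcal E_{(v+1,v)}\to\mathcal E_{(v+1,v)}*\mathcal E_{(1,1)} .$$
For the remaining vectors, write $\mathbf a=\mathbf b+\mathbf b'$ as above, with $\mu(\mathbf b)>\mu(\mathbf b')$. Apply $\Phi$ to the triangle of Proposition 4.5. By induction, $\Phi\mathcal E_{\mathbf a}$ is the cone of a map
$$\mathcal E_{U\mathbf b}*\mathcal E_{U\mathbf b'}\to\mathcal E_{U\mathbf b'}*\mathcal E_{U\mathbf b}.$$
In both cases the cone is punctual. By Proposition 4.5, the map is nonzero and its cone is $\mathcal E_{U\mathbf a}$.

*Step 3: a single slope.* Let $\mathbf a$ be primitive. The ring $\mathcal R_1$ is reduced, so Lemma 5.5 shows that $\Phi$ induces the identity on $\operatorname{End}^*(\mathcal E_{\mathbf a})=\mathcal R_1$. By compatibility with products, the homomorphism
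$$\Phi\colon\operatorname{End}^*(\mathcal E_{\mathbf a}^{*n})\to\operatorname{End}^*(\mathcal E_{U\mathbf a}^{*n})$$
is the identity on $\mathcal R_n$. It sends $u_w$ to a unit that acts on $\mathcal R_n$ by $w$. By Theorem 4.1, such a unit is a nonzero scalar multiple of $u_w$. So the homomorphism is bijective, and $\Phi\colon\mathbb S(n\mathbf a)\to\mathbb S(nU\mathbf a)$ is an equivalence.

*Step 4: all slopes.* The map $U$ induces an increasing bijection from the slopes in $(0,\infty)$ to those in $(0,1)$. By Step 3 and Theorem 2.2, $\Phi$ restricts to equivalences
$$\mathbb S_\gamma\xrightarrow{\ \sim\ }\mathbb S_{U\gamma},\qquad\mathbb S^\gamma\xrightarrow{\ \sim\ }\mathbb S^{U\gamma}.$$
Each of the two families generates. It is therefore enough to prove full faithfulness on $\operatorname{Hom}^*(A,B)$ for $A\in\mathbb S_\gamma$ and $B\in\mathbb S^{\gamma'}$.

If $\gamma\ne\gamma'$, both this space and $\operatorname{Hom}^*(\Phi A,\Phi B)$ vanish by Lemma 3.3(1). Suppose $\gamma=\gamma'$. Lemma 3.3 gives a triangle $B_\gamma\to B\to B'$, with $B_\gamma\in\mathbb S_\gamma$ and with $B'$ generated by the $\mathbb S_\eta$ for $\eta<\gamma$. By Lemma 3.3(2), the object $B'$ is also generated by the $\mathbb S^\eta$ for $\eta<\gamma$. Hence
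$$\operatorname{Hom}^*(A,B')=0=\operatorname{Hom}^*(\Phi A,\Phi B').$$
We may thus replace $B$ by $B_\gamma$, for which the assertion is known.

So $\Phi$ is fully faithful. Its image is generated by the $\mathbb S_{U\gamma}$, and therefore equals $\mathcal D_{(0,1)}(U\mathbf a)$. ∎

### 5.4. Proofs of the main results

*Proof of Theorem 1.1.* Put $\iota A=\sigma A\otimes\det V$. This involution reverses products and sends $(d,v)$ to $(d,d-v)$. It exchanges $E$ with $E_1$ and preserves $\mathcal D_{(0,1)}$. Define
$$\Psi=\Phi^{-1}\iota\,\Phi .$$
On degrees it acts by $(d,v)\mapsto(d+v,v)\mapsto(d+v,d)\mapsto(v,d)$. By Theorem 5.1, it is an involution that reverses products and takes $\mathbb S(d)_v$ onto $\mathbb S(v)_d$.

Applying $\iota$ to (5.1) gives the triangle
$$\iota\Phi A*E\to E*\iota\Phi A\to\iota\Phi(A\otimes V).$$
Its last term lies in $\mathcal D_{>0}$. Applying $\operatorname{pr}$, we obtain $\iota\Phi(A\otimes V)\cong\mathsf H\iota\Phi A$. Since $\Phi$ commutes with $\mathsf H$, this says that $\Psi(A\otimes V)\cong\mathsf H\Psi A$. ∎

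*Proof of Theorem 1.2.* The functors $\sigma$ and $-\otimes\det V$ permute the words $E_{\mathbf a}$, and hence the objects $\mathcal E_{\mathbf a}$ by (4.1). By Theorem 5.1, $\Psi$ also permutes the $\mathcal E_{\mathbf a}$. So these three functors have the required properties. It remains to factor $g$ into their matrices and inverses, using $\Psi$ only on positive slopes.

Let $\lambda(d,v)=ad+bv$ be the length of $g(d,v)$. We use induction on $|b|$. If $b=0$, then $g(d,v)=(d,\pm v+md)$ for some $m$, and $\sigma$ and powers of $\det V$ suffice.

If $b\ne0$, we may use $\sigma$ to arrange $b>0$. We may then use a power of $\det V$ to arrange $-b<a\le0$. The inequalities $d>0$ and $\lambda>0$ now force $v>0$, so $\Psi$ is defined on $\mathcal D_I$. After applying $\Psi$, the linear form becomes $bd+av$. As $|a|<|b|$, the induction applies. ∎

*Proof of Corollary 1.4.* Apply Theorem 1.2 with $I=\{v/d\}$ and $g(d,v)=(1,0)$. This gives the equivalences.

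The complex of [PT2, Definition 2.3] is a nonzero object of $\mathbb S(d)_v$. By construction, it is an exterior product whose factor along the trace directions is $\mathcal O_{\mathbb C^2}$. Its Koszul dual is therefore pulled back from traceless triples. So $\operatorname{Hom}^*(\mathcal E_{(d,v)},-)$ takes it to a nonzero free $\mathcal R_1$-module. It is thus a nonempty sum of twists of $\mathcal E_{(d,v)}$, and it generates. ∎

**Remark 5.6.** All the functors above are linear over $D^b(BT)$, and $D^b(\mathscr C(d))$ is generated by $T$-equivariant complexes. The equivalences therefore induce equivalences between the corresponding categories without $T$-equivariance.
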